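# Rational functions over ℚ are at most 16-to-1 outside a finite set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Zieve's conjecture that, for every nonconstant $f\in\mathbb Q(x)$, all but finitely many rational numbers have at most 16 rational preimages. For morphisms of arbitrary curves over $\mathbb Q$ the bound is 32. Both bounds are sharp. Over any number field we obtain a bound depending only on the degree of the field. The proof combines the Riemann–Hurwitz formula for fibre products with a sumset inequality in the monodromy group.

## 1. Introduction

Curves are smooth, projective and geometrically irreducible unless stated otherwise, and morphisms between them are nonconstant. Number fields are subfields of $\mathbb C$. For a morphism $f:X\to Y$ over a number field $K$, let $N_K(f)$ be the least integer such that all but finitely many $y\in Y(K)$ have at most $N_K(f)$ preimages in $X(K)$.

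If $f$ is an isogeny of elliptic curves of positive rank, then $N_K(f)$ is the number of rational points in its kernel. A bound on $N_K(f)$ independent of $f$ therefore extends the uniform boundedness of torsion on elliptic curves to all maps of curves.

**Conjecture** (Zieve; see [NZ, §1]). Every nonconstant $f\in\mathbb Q(x)$ satisfies $N_{\mathbb Q}(f)\le16$.

### Previous results

- Carney, Hortsch and Zieve showed that $N_{\mathbb Q}(f)\le 6$ for polynomials; see [Wa] for the statement.
- In 2017 Neftin [Ne] announced the bound 32 for rational maps over $\mathbb Q$ of sufficiently large degree, in joint work with Do, Segol and Zieve. I know of no published proof.
- Neftin and Zieve [NZ] determined the monodromy groups of indecomposable covers of bounded genus and large degree, using the classification of finite simple groups. They list the conjecture among the problems in which this plays a key role, referring to work of Segol, which I have not consulted.

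### New results

**Theorem 1.** Every nonconstant $f\in\mathbb Q(x)$ satisfies $N_{\mathbb Q}(f)\le16$. Every morphism $f$ of curves over $\mathbb Q$ satisfies $N_{\mathbb Q}(f)\le32$. Both bounds are attained.

There is no hypothesis on the degree or the decomposability of $f$.

Let $M(K)$ be the largest order of the torsion group of an elliptic curve over $K$. Let $M(d)$ be the maximum of $M(K)$ over all $K$ with $[K:\mathbb Q]\le d$. Mazur [Ma] proved that $M(\mathbb Q)=16$, and Merel [Me] proved that $M(d)$ is finite.

Let $p(K)$ be the largest order of a finite subgroup of $\mathrm{PGL}_2(K)$. If $[K:\mathbb Q]\le d$, an element of order $n$ in this group forces $\sqrt{n/2}\le\varphi(n)\le2d$. Hence $p(K)\le\max\{60,16d^2\}$.

**Theorem 2.**

(a) Every morphism $f$ of curves over a number field $K$ satisfies
$$N_K(f)\le\max\{40,\ p(K),\ 6M(K)\}.$$
In particular, $N_K(f)$ is bounded in terms of $[K:\mathbb Q]$ alone.

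(b) Let $f$ be a nonconstant rational function over a number field $K_0$, and let $d\ge1$. There is a finite set $\Sigma\subset\mathbb P^1(\overline{\mathbb Q})$ such that, for every $K\supseteq K_0$ with $[K:\mathbb Q]\le d$, every $y\notin\Sigma$ has at most $\max\{336d,\,16d^2,\,6M(d)\}$ preimages in $\mathbb P^1(K)$.

### Method

We follow the strategy of Larsen and Shi [LS], who study irreducible fibre products of genus zero. They apply Riemann–Hurwitz to the projections onto the factors, which forces the ramification to be nearly homogeneous. The resulting indices form an A‑D‑E triple. They then obtain a contradiction from the corresponding spherical Galois cover, which turns out to be a common subcover. Related near-homogeneity arguments appear in [NZ], where the idea is credited to Do and Zieve. See [Pa] for other genus bounds for fibre products.

We carry out this strategy for one component of an $N$-fold fibre power. The obstacle is that ramification indices alone do not determine the genus of a single component. The new observation is that the ramification of a projection is a weighted sum of boundaries in a Cayley digraph of the monodromy group. An inequality of Olson and Hamidoune bounds these boundaries from below. No computer calculation or classification of finite simple groups is used.

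We use the following standard facts freely.

- A finite subgroup of $\mathrm{PGL}_2(\mathbb C)$ is cyclic, dihedral, $A_4$, $S_4$ or $A_5$. Over $\mathbb R$ only cyclic and dihedral groups occur. Over $\mathbb Q$ the possible orders are $1,2,3,4,6,8,12$.
- A finite group of automorphisms of a genus-one curve is solvable. An automorphism with a fixed point has order $1,2,3,4$ or $6$.
- (Abhyankar's lemma.) In characteristic zero, a ramification index in a compositum of covers is the least common multiple of the corresponding indices in the factors.

We write $\chi(C)=2g(C)-2$.

## 2. Configurations

An *$N$-configuration* over a field $K\subseteq\mathbb C$ consists of a morphism $f:X\to T$ and distinct morphisms $x_1,\dots,x_N:C\to X$, all over $K$, such that $h=f x_i$ is independent of $i$. It is *reduced* if:

- **(R1)** the fields $x_i^*K(X)$ generate $K(C)$;
- **(R2)** every $\phi\in K(X)$ with $\phi x_1=\dots=\phi x_N$ lies in $f^*K(T)$.

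Any configuration can be made reduced without changing $X$ or $N$. Replace $K(C)$ by the compositum in (R1), and replace $K(T)$ by the field of functions described in (R2).

Reducedness persists over $\mathbb C$. For (R2), note that these functions form the kernel of a $K(T)$-linear map $K(X)\to K(C)^{N-1}$, and tensor with $\mathbb C(T)$.

Given a reduced configuration, let $Z\xrightarrow{\rho}C\xrightarrow{h}T$ be the Galois closure of $h$ over $\mathbb C$. By (R1), it is also the Galois closure of $f$. Our main geometric result is the following.

**Theorem 3.** Consider a reduced $N$-configuration with $g(Z)\ge2$.

(a) If $g(C)\le1$, then $g(X)=0$ and $N\le40$.

(b) If $g(C)\le1$, the configuration is defined over $\mathbb Q$, and $C(\mathbb Q)\neq\emptyset$, then $N\le16$.

(c) If $g(X)=0$, then every morphism $C\to\mathbb P^1$ has degree greater than $N/168$.

We fix the following notation for a reduced configuration. Put $G=\operatorname{Aut}(Z/T)$ and $\pi=x_1\rho$. Let $\Omega$ be the set of $T$-morphisms $Z\to X$. The group $G$ acts faithfully and transitively on $\Omega$, on the right, by composition. Put
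$$S=\{x_1\rho,\dots,x_N\rho\},\qquad D=\{a\in G:\pi a\in S\}.$$
Let $H$ be the stabilizer of $\pi$, and let $J$ be the pointwise stabilizer of $S$.

Then $X=Z/H$, and $C=Z/J$ by (R1). The subgroup $H$ is *core-free*: it contains no nontrivial normal subgroup of $G$. Moreover,
$$1\in D,\qquad HDJ=D,\qquad |D|=N|H|,\qquad aJa^{-1}\subseteq H\quad(a\in D).$$

Finally, **$D$ generates $G$**. Indeed, since $H\subseteq D$, a $D$-invariant function on $Z$ has the form $\phi\pi$ with $\phi x_1=\dots=\phi x_N$. By (R2) it is $G$-invariant.

## 3. The fixed-point inequality

For a proper generating subset $D$ of a finite group $G$ with $1\in D$, put
$$\lambda(D)=\min\{|DU|-|U|:\ \emptyset\ne U\subseteq G,\ DU\ne G\}.$$
The inequality $\lambda(D)\ge|D|/2$ is due to J. E. Olson [O1], and the argument below is Hamidoune's [Ha]. We include it because we need the subgroup it produces.

**Lemma 4.** Suppose that $HDJ=D$ for subgroups $H,J$, possibly trivial. There are a subgroup $Q$ and an integer $k\ge2$ such that $\lambda(D)=(k-1)|Q|$ and one of the following holds:

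1. $J\le Q$ and $|DQ|=k|Q|$;
2. $H\le Q$ and $|QD|=k|Q|$.

In particular, $\lambda(D)\ge\frac{k-1}{k}|D|\ge\frac12|D|$.

*Proof.* Call $(U,V)$ a *pair* if $U,V\subseteq G$ are nonempty and $DU\cap V=\emptyset$. Its *size* is $|U|+|V|$. The maximal size is $|G|-\lambda(D)$, and right translates of pairs are pairs. Among pairs of maximal size, choose one minimizing $\min(|U|,|V|)$. Since $(JU,HV)$ is also a pair, $JU=U$ and $HV=V$.

Suppose that $|U|\le|V|$. Translate so that $1\in U$, and let $g\in U$. Both
$$(U\cap Ug,\ V\cup Vg)\quad\text{and}\quad(U\cup Ug,\ V\cap Vg)$$
satisfy the disjointness condition, and their sizes sum to $2(|U|+|V|)$. The first is a pair, because $g\in U\cap Ug$. If $V\cap Vg$ were empty, the first would have size greater than $2|V|\ge|U|+|V|$, which is impossible. So both are pairs of maximal size.

Minimality gives $Ug=U$ for all $g\in U$. Thus $Q=U$ is a proper subgroup containing $J$, and $\lambda(D)=|DQ|-|Q|$. Since $D$ generates $G$, the set $DQ$ is a union of $k\ge2$ cosets of $Q$.

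If $|V|<|U|$, apply the same argument to $(V,U)$, which is a pair for $D^{-1}$. This gives the second alternative with $Q=V$. ∎

Now let $G$ be any finite group of automorphisms of a complex curve $Z$. For each $t\in Z/G$, choose an inertia group $I_t$; it is cyclic, of order $o_t$. For a function $\Phi$ on $G\setminus\{1\}$, write
$$\langle\Phi\rangle=\sum_t\frac1{o_t}\sum_{1\ne\tau\in I_t}\Phi(\tau).$$
Given subgroups $H,J$, put
$$F_\tau=\{g:g\tau g^{-1}\in H\},\qquad U_\tau=\{g:g\tau g^{-1}\in J\}.$$
Riemann–Hurwitz for $Z\to Z/H$ and $Z\to Z/J$ gives
$$\chi(Z)=|H|\chi(Z/H)+\langle|F_\tau|\rangle=|J|\chi(Z/J)+\langle|U_\tau|\rangle.\tag{1}$$
Indeed, if $z$ has stabilizer $I_t$, then $gz$ runs $o_t$ times through the fibre over $t$. The ramification index of $Z\to Z/H$ at $gz$ is $|H\cap gI_tg^{-1}|$.

Call $\tau\neq1$ *active* if $U_\tau\neq\emptyset$, that is, if $\tau$ is conjugate to an element of $J$. Define the *weight*
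$$w=\sum_t\frac{\#\{\text{active elements of }I_t\}}{o_t}.$$
It does not depend on $H$.

**Proposition 5.** Suppose that $H$ is core-free and $J\ne1$. Let $D\ni1$ generate $G$, with $aJa^{-1}\subseteq H$ for all $a\in D$. Then $D\ne G$, and every active $\tau$ satisfies
$$|F_\tau|-|U_\tau|\ge\lambda(D)\ge|D|/2.\tag{2}$$
If moreover $g(Z/J)\le1$, then
$$\lambda(D)\,w\le-|H|\chi(Z/H)\le2|H|.\tag{3}$$

*Proof.* The hypothesis gives $DU_\tau\subseteq F_\tau$. Since $H$ is core-free, $F_\tau\ne G$ for $\tau\ne1$. Active elements exist in $G$, so $D\neq G$, and (2) follows from Lemma 4.

For inactive $\tau$, we have $|F_\tau|-|U_\tau|\ge0$. Thus (1) gives
$$\lambda(D)w\le|J|\chi(Z/J)-|H|\chi(Z/H),$$
which implies (3). ∎

We also record an immediate consequence of the definitions:

**(A)** If $Z/J\to Z/G$ has a point of ramification index $e$ over $t$, then every nontrivial element of the index-$e$ subgroup of $I_t$ is active.

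## 4. Platonic ramification

In this section and the next, fix a reduced $N$-configuration with $g(C)\le1$ and $g(Z)\ge2$.

The map $Z\to C$ is ramified, so $J\ne1$ and $w>0$. By (3), $X$ has genus zero, hence so does $T$. Since $\lambda(D)\ge N|H|/2$, we also obtain
$$Nw\le4.\tag{4}$$

Let $m_t$ be the smallest ramification index of $h:C\to T$ over $t$. Since $Z$ is the Galois closure of $h$, the least common multiple of these indices is $o_t$. In particular $m_t\mid o_t$. By (A),
$$w\ge\sum_t\Big(\frac1{m_t}-\frac1{o_t}\Big),\tag{5}$$
and each nonzero summand is at least $1/(2m_t)$.

**Lemma 6.** If $N\ge17$, then $Z\to T$ has exactly three branch points. At these points, $(m_t)=(2,3,m)$ with $m\in\{3,4,5\}$. The sum in (5) is at least $1/(2m)$.

*Proof.* Since $g(Z)\ge2$, we have $\sum(1-1/o_t)>2$. Riemann–Hurwitz for $h$ gives
$$2\ge\sum_t\Big(1-\frac{|h^{-1}(t)|}{\deg h}\Big)\ge\sum_t\Big(1-\frac1{m_t}\Big).$$
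If the last sum were 2, all indices over each $t$ would equal $m_t$. Then $o_t=m_t$ for all $t$, a contradiction. Thus
$$\sum_t\Big(1-\frac1{m_t}\Big)<2<\sum_t\Big(1-\frac1{o_t}\Big).\tag{6}$$

By (4), $w<1/4$. Hence (5) shows that $o_t=m_t$ whenever $m_t\le2$. In particular, $m_t\ge2$ at every branch point.

The left inequality in (6) now allows at most three branch points, and the right one requires at least three. The triple $(m_t)$ is therefore $(2,2,n)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. In the first case two of the $o_t$ equal 2, contrary to (6). Finally, (6) shows that $m_t\ne o_t$ for some $t$. ∎

**Proof of Theorem 3(a).** We have seen that $g(X)=0$. If $N\ge17$, Lemma 6 gives $w\ge1/10$, so $N\le40$ by (4). ∎

**Remark.** Over $\mathbb C$, the number 40 cannot be replaced by anything less than 24. Let $T=\mathbb P^1/S_4$ be the octahedral quotient. Let $X\to\mathbb P^1$ be the $(\mathbb Z/2)^2$-cover branched at the vertices of a face. Let $C\to\mathbb P^1$ be the $(\mathbb Z/2)^3$-cover branched at the vertices of that face and an adjacent one. Then $g(X)=0$ and $g(C)=1$.

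Six rotations carry one of these two faces to the first, and each lifts to four maps $C\to X$. The rotations generate $S_4$, so the resulting 24-configuration is reduced. Here $(o_t)=(2,3,8)$, so $g(Z)\ge2$. Thus Theorem 3(b) must use the ground field.

## 5. Proof of Theorem 3(b)

Assume in addition that the configuration is defined over $\mathbb Q$, that $C(\mathbb Q)\ne\emptyset$, and that $N\ge17$. Then $X\cong\mathbb P^1_{\mathbb Q}$, and $C(\mathbb R)$ is infinite. We derive a contradiction in three steps.

### Step 1. Every ramification index of $h$ over $t$ is divisible by $m_t$

Suppose that an index $e$ over $t$ is not divisible by $m_t$. Then the index-$e$ subgroup of $I_t$ is not contained in the index-$m_t$ subgroup. By (A), $I_t$ has at least $o_t/m_t$ active elements. Since $w<1/4$, we get $m_t=5$.

The index-$e$ subgroup now has order divisible by 5, and at least four of its elements lie outside the index-5 subgroup. Therefore
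$$w>1/5,\qquad\text{and }I_t\text{ contains an active element }\tau\text{ of order }5.$$

By (3), $\lambda(D)<10|H|$. Apply Lemma 4. If $k\ge3$, then $\lambda(D)\ge\frac23\cdot17|H|>10|H|$. So $k=2$, and
$$\lambda(D)=|Q|,\qquad 17|H|\le|D|\le2|Q|<20|H|.\tag{7}$$

**Case 1: $J\le Q$ and $|DQ|=2|Q|$.**

Put $S'=SQ\subseteq\Omega$. Then $|S'|=2|Q|/|H|\in\{17,18,19\}$. For $s\in S'$, the stabilizers satisfy
$$[G_s:Q_s]=\frac{|H|\,|sQ|}{|Q|}=\frac{2|sQ|}{|S'|}.$$
This index is therefore 1 or 2. In particular $[H:H\cap Q]\le2$. Also, either $Q$ is transitive on $S'$ or it has two orbits of length 9. So every orbit length lies in $\{9,17,18,19\}$.

We claim that $J$ acts trivially on $S'$. It fixes $S$ pointwise, so otherwise $|S|=17$, $|S'|=19$, and $J$ induces a transposition. A transitive group of prime degree containing a transposition is the full symmetric group. The setwise stabilizer of $S$ in $Q$ would then induce $S_{17}$ on $S$, with kernel $J$. Thus $S_{17}$ would act faithfully on $C=Z/J$, which is impossible since $g(C)\le1$.

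Hence $J$ is exactly the kernel of the action of $Q$ on $S'$. The group $Q/J$ acts faithfully on both $S'$ and $C$.

By (2), $F_\tau\neq U_\tau$. So some conjugate $\sigma$ of $\tau$ lies in $H\setminus J$. It has odd order, so it lies in $H\cap Q$. It also fixes a point of $Z$. Its image $\bar\sigma\in Q/J$ is therefore an automorphism of $C$ of order 5 with a fixed point. Consequently $g(C)=0$, and $Q/J$ is cyclic, dihedral or $A_5$.

None of $9,17,18,19$ divides 60, so $A_5$ is excluded. Thus $\langle\bar\sigma\rangle$ is normal in $Q/J$, and its orbits inside any one $Q$-orbit have equal length. None of $9,17,18,19$ is divisible by 5, so $\bar\sigma$ acts trivially on $S'$. This contradicts faithfulness.

**Case 2: $H\le Q$ and $|QD|=2|Q|$.**

By (7), $[Q:H]=9$. The set $\pi QD\subseteq\Omega$ has 18 elements and is $J$-stable. The group $J$ fixes at least 17 of them, hence all of them. Thus
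$$aJa^{-1}\subseteq H_1:=\bigcap_{q\in Q}q^{-1}Hq\qquad(a\in D).$$
Apply (3) with $H_1$ in place of $H$. It gives
$$2|H_1|\ge\lambda(D)w>\tfrac95|H|.$$
So $H_1=H$, and $H$ is normal in $Q$. Therefore $Q/H$ is a group of nine automorphisms $\gamma_q$ of $X$, defined by $\gamma_q\pi=\pi q$.

The set $QD$ consists of two cosets of $Q$, and $QD\setminus D$ is empty or a single coset of $H$. So $Qa\subseteq D$ for some $a\in D$. Write $\pi a=x_i\rho$. For each $q\in Q$, we then have $\gamma_qx_i=x_j$ for some $j$.

Since $x_i$ and $x_j$ are defined over $\mathbb Q$ and $x_i$ is surjective, $\gamma_q$ is defined over $\mathbb Q$. But $\mathrm{PGL}_2(\mathbb Q)$ has no subgroup of order 9. This completes Step 1.

### Step 2. Comparison with the Platonic cover

The triangle group of type $(2,3,m)$ is $\Gamma=A_4$, $S_4$ or $A_5$, according as $m=3$, $4$ or $5$. Hence there is a $\Gamma$-cover $Z_0\to T$, with $g(Z_0)=0$, whose ramification index over every $t$ is $m_t$. By the presentation of the triangle group, it dominates every cover of $T$ whose indices over each $t$ divide $m_t$.

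Let $\tilde Z$ be the compositum of $Z$ and $Z_0$ over $T$, with group $\tilde G\le G\times\Gamma$. Let $\tilde H,\tilde J,\tilde D$ be the preimages of $H,J,D$ in $\tilde G$. Let $R$ be the kernel of $\tilde G\to\Gamma$, and put
$$H_0=\tilde H\cap R,\qquad J_0=\tilde J\cap R.$$
Let $\Delta\cong\tilde H/H_0$ be the image of $\tilde H$ in $\Gamma$.

The set $\tilde D$ generates $\tilde G$, and $aJ_0a^{-1}\subseteq H_0$ for $a\in\tilde D$. The subgroup $H_0$ is core-free, because its core has trivial image in both $G$ and $\Gamma$.

The curve $C_0=\tilde Z/J_0$ is the compositum of $C$ and $Z_0$. By Step 1 and Abhyankar's lemma, $C_0\to C$ is unramified. Thus $g(C_0)\le1$, and in particular $J_0\ne1$.

The inertia groups of $\tilde Z\to T$ still have orders $o_t$, and $C_0\to T$ has a point of index $m_t$ over each $t$. By (A) and Lemma 6, the weight of $J_0$ in $\tilde G$ is at least $1/(2m)$. Proposition 5 gives
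$$\frac{N|\tilde H|}{2}\cdot\frac1{2m}\le2|H_0|,\qquad\text{that is,}\qquad N|\Delta|\le8m.$$
Since $N\ge17$, either $\Delta=1$, or $|\Delta|=2$ and $\Gamma=A_5$.

### Step 3. Complex conjugation

Inside $\mathbb C(\tilde Z)$, consider the field
$$L=\mathbb C(X)\cap\mathbb C(Z_0)=\mathbb C(Z_0)^\Delta.$$
It is the largest intermediate field of $\mathbb C(X)/\mathbb C(T)$ whose ramification indices over each $t$ divide $m_t$. The maps $f$ and $h$ are real, so $m_{\bar t}=m_t$. Hence $L$ is stable under the complex conjugation of $\mathbb C(X)$.

*Suppose that $\Delta=1$.* Then $L$ descends to a factorization $X\xrightarrow{\psi}W\to T$ over $\mathbb R$, with $W_{\mathbb C}=Z_0$. Since $X(\mathbb R)\ne\emptyset$, we have $W\cong\mathbb P^1_{\mathbb R}$.

For each $i$ there is a unique $\gamma_i\in\Gamma$ with $\psi x_i=\gamma_i\psi x_1$. By uniqueness, $\gamma_i$ is real. By (R2), a function on $W$ invariant under all the $\gamma_i$ comes from $T$. So the $\gamma_i$ generate $\Gamma$. This embeds $A_4$, $S_4$ or $A_5$ in $\mathrm{PGL}_2(\mathbb R)$, a contradiction.

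*Suppose that $|\Delta|=2$ and $\Gamma=A_5$.* An involution of $A_5$ lies in exactly one subgroup of index 5. So $L$ has a unique subfield of degree 5 over $\mathbb C(T)$. This subfield is stable under conjugation, and gives a factorization $X\xrightarrow{\psi}W\xrightarrow{P}T$ over $\mathbb R$.

The curve $W$ has genus zero, and $P$ has ramification types $(1,2,2)$, $(1,1,3)$ and $(5)$. The points of index 3 and 5 are unique, hence real. In suitable real coordinates, $P$ is therefore a real quintic polynomial with
$$P'(x)=cx^2(x-\alpha)(x-\beta),\qquad\alpha\ne\beta,\qquad P(\alpha)=P(\beta).$$
If $\alpha$ and $\beta$ were real, $P$ would be strictly monotone between them, which is impossible. They are thus complex conjugates, and $P$ is strictly monotone on $\mathbb R$.

So $P$ is injective on $W(\mathbb R)$. The maps $\psi x_i$ therefore agree on the infinite set $C(\mathbb R)$, and hence are equal. This contradicts (R2), and proves Theorem 3(b). ∎

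## 6. Proof of Theorem 3(c)

Assume $g(X)=0$ and $g(Z)\ge2$. Let $\ell=[H:J]$ be the common degree of the $x_i$. For every $\tau\ne1$,
$$|F_\tau|-|U_\tau|\ge\frac{|D|}{2|G|}\,|F_\tau|.$$
This follows from (2) if $\tau$ is active, and is trivial otherwise. By (1) and Hurwitz's bound $\chi(Z)\ge|G|/42$,
$$|J|\chi(C)+2|H|\ge\frac{|D|}{2|G|}\big(\chi(Z)+2|H|\big)>\frac{N|H|}{84}.$$
Thus
$$\chi(C)/\ell+2>N/84.\tag{8}$$

Let $\phi\in\mathbb C(C)$ have degree $n\geq1$. Regard the $x_i$ as functions, and put $L_i=\mathbb C(\phi,x_1,\dots,x_i)$. Let $g_i$ be the genus of $L_i$, and put $n_i=[\mathbb C(C):L_i]$ and $b_i=n_{i-1}/n_i$. Then $n_0=n$ and $n_N=1$.

The Castelnuovo–Severi inequality [St, Theorem 3.11.3], applied to the subfields $L_{i-1}$ and $\mathbb C(x_i)$ generating $L_i$, says that
$$g_i\le b_ig_{i-1}+(b_i-1)(\ell/n_i-1).$$
Equivalently,
$$n_i(g_i-1)\le n_{i-1}(g_{i-1}-1)+(b_i-1)\ell.$$
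Since $\prod b_i=n$, we have $\sum(b_i-1)\le n-1$. Summing gives $g(C)-1<(n-1)\ell$, that is, $\chi(C)/\ell+2<2n$. With (8), this yields $N<168n$. ∎

## 7. Galois closures of genus at most one

We use L. D. Olson's theorem [O2]: an elliptic curve over $\mathbb Q$ with complex multiplication over $\mathbb C$ has at most 6 rational torsion points.

**Proposition 7.** Consider a reduced $N$-configuration over a number field $K$, with $C(K)\ne\emptyset$ and $g(Z)\le1$. Then
$$N\le\max\{30,\ p(K),\ 6M(K)\}.$$
If $K=\mathbb Q$, then $N\le32$. If also $g(X)=0$, then $N\le16$.

*Proof.* **Suppose that $g(Z)=0$.** Then $X$ and $C$ are isomorphic to $\mathbb P^1_K$. We show that $N\le\max\{30,p(K)\}$, and that $N\le12$ when $K=\mathbb Q$.

If $H=1$, then $x_i=\gamma_ix_1$ for distinct $K$-rational elements $\gamma_i$ of $\operatorname{Aut}(X/T)$. So $N\le p(K)$. Assume now that $H\neq1$. Then $G$ is nonabelian and $N\le|G|/2$, which settles the cases $A_4$ and $S_4$.

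If $G$ is dihedral, then $H$ is generated by a reflection, and $\Omega$ is the vertex set of a regular polygon. A nontrivial element fixes at most two points. So either $N\le2$, or $J=1$ and we may identify $Z$ with $C$.

In the latter case, each $x_i$ has degree 2, and its deck involution is a $K$-rational reflection in $G$. Each reflection arises from at most two of the $x_i$. The group of $K$-rational elements of $G$ thus contains at least $N/2$ reflections, so it has order at least $N$. Hence $N\le p(K)$.

If $G=A_5$, then $N\le30$. Suppose that $K=\mathbb Q$. If $1\neq\tau\in J$, then $N\le|F_\tau|/|H|\le|C_G(\tau)|\le5$. If $J=1$, complex conjugation acts on $G=\operatorname{Aut}(C/T)$. Its fixed subgroup is proper, so has order at most 12. For $a\in D$, the map $\pi a$ is real, so $\bar aa^{-1}\in H$. Each fibre of $a\mapsto\bar aa^{-1}$ lies in a coset of the fixed subgroup. Hence $|D|\le12|H|$.

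**Suppose that $g(Z)=1$.** Let $\omega\neq0$ be a holomorphic differential on $Z$, and define $\varepsilon:G\to\mathbb C^\times$ by $g^*\omega=\varepsilon(g)\omega$. Put $r=|\varepsilon(G)|$ and $s=|\varepsilon(H)|$. Then $s\mid r$ and $r\in\{1,2,3,4,6\}$. The kernel of $\varepsilon$ consists of translations, so $g(X)=0$ implies $s\ge2$.

Write $\omega^s=\pi^*\xi$ for a meromorphic $s$-differential $\xi$ on $X$. If $f$ has ramification index $e$ at a point $x$, the order of $\xi$ there is $-s(1-e/o_{f(x)})$. Each $o_t$ is the least common multiple of the indices of $f$ over $t$, so the divisor of $\xi$ is defined over $K$. By Hilbert 90, we may scale $\omega$ so that $\xi$ is defined over $K$.

Pulling back to $Z$ shows that $x_i^*\xi=\zeta_i\,x_1^*\xi$ with $\zeta_i^{r/s}=1$. Both differentials are defined over $K$, so $\zeta_i\in K$.

*Claim.* For each $\zeta$, the number of $i$ with $\zeta_i=\zeta$ is at most $|E(K)_{\rm tors}|$ for some elliptic curve $E/K$ isogenous to $Z$ over $\mathbb C$.

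We need only consider values $\zeta$ that occur. Let $\theta$ be the common value of $x_i^*\xi$ for these $i$. Choose a point of $C(K)$ at which $\theta$ has neither a zero nor a pole. If $g(C)=0$, this is possible because $C(K)$ is infinite. If $g(C)=1$, every point works because $\rho$ is unramified.

Expansion at this point embeds $K(C)$ in $K((z))$. After multiplying $\xi$ by an element of $K^\times$, and rescaling $\omega$ and $\theta$ accordingly, we have $\theta=\alpha^s$ with $\alpha\in K((z))\,dz$.

Write $\xi=u\,(dv)^s$ with $u,v\in K(X)$. The function $y=\omega/\pi^*dv$ on $Z$ satisfies $y^s=\pi^*u$, and its stabilizer in $H$ is $H\cap\ker\varepsilon$, of index $s$. So $K(X)(u^{1/s})$ is the function field of a curve $E/K$ with
$$E_{\mathbb C}=Z/(H\cap\ker\varepsilon).$$
This curve has genus one, and $y\,dv$ is a nonzero holomorphic differential on it.

For each $i$ under consideration, extend $x_i^*$ to an embedding $K(E)\to K((z))$ by sending $y$ to $\alpha/d(x_i^*v)$. In particular $E(K)\ne\emptyset$, so we may regard $E$ as an elliptic curve. The images of these embeddings generate the function field of a curve $C'/K$. We obtain distinct $K$-morphisms $\tilde x_i:C'\to E$, all pulling $y\,dv$ back to the same differential.

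Their differences are therefore constant elements of $E(K)$. Translation by any of these differences preserves the nonconstant map $E\to T$, so each difference is torsion. This proves the claim.

There are at most $r/s\le6$ values of $\zeta$, so $N\le6M(K)$. For $K=\mathbb Q$ there are at most two, so $N\le32$ by Mazur's theorem.

Finally, suppose that $K=\mathbb Q$ and $g(X)=0$. If $r=s$, there is only one value of $\zeta$, so $N\le16$. Otherwise $r>s\ge2$, so $Z$ has complex multiplication. Then $N\le2\cdot6=12$. ∎

## 8. Proofs of Theorems 1 and 2

Let $f:X\to Y$ be a morphism over $K$, and let $Y^\circ$ be the complement of its branch locus. Let $V_N\to Y^\circ$ be the finite étale cover parametrizing ordered $N$-tuples of distinct points in one fibre of $f$. It is a smooth, possibly disconnected, curve.

If $N_K(f)\ge N$, some component of $V_N$ has infinitely many $K$-points. This component is geometrically irreducible. By Faltings' theorem [Fa], its smooth completion has genus at most one. The coordinate projections form an $N$-configuration. After reducing it, we conclude:

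> If $N_K(f)\ge N$, there is a reduced $N$-configuration over $K$ with the same curve $X$, with $g(C)\le1$, and with $C(K)\neq\emptyset$.

**Proof of Theorem 2(a).** Apply Theorem 3(a) if $g(Z)\ge2$, and Proposition 7 otherwise. ∎

**Proof of Theorem 1.** If $g(Z)\ge2$, then $N\le16$ by Theorem 3(b). Otherwise, Proposition 7 gives $N\le32$, and $N\le16$ when $X=\mathbb P^1$.

For sharpness, take an elliptic curve $E/\mathbb Q$ of positive rank with torsion group $A\cong\mathbb Z/2\times\mathbb Z/8$. Such curves exist by [AM]. Let $P\in E(\mathbb Q)$ have infinite order. The 32 points $\pm P+a$, for $a\in A$, are distinct and lie in one fibre of $E\to(E/A)/\{\pm1\}$. Their 16 distinct $x$-coordinates lie in one fibre of the rational function
$$E/\{\pm1\}\longrightarrow(E/A)/\{\pm1\}.$$
Varying $P$ gives infinitely many such fibres. ∎

**Proof of Theorem 2(b).** We use Frey's theorem [Fr]: if a curve over a number field $K$ has a $K$-point and infinitely many points of degree at most $d$ over $K$, then it has a morphism to $\mathbb P^1$ of degree at most $2d$.

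Let $N$ be one more than the stated bound, and suppose that no finite $\Sigma$ works. Then some geometric component of $V_N$ has infinitely many points, each defined over an extension of $K_0$ of absolute degree at most $d$. Fix one such point and its field $K$.

Since $V_N$ is smooth, this component is defined over $K$. Its completion $C$ has a $K$-point and infinitely many points of degree at most $d$ over $K$. So $C$ has a morphism to $\mathbb P^1$ of degree at most $2d$.

The coordinate projections already satisfy (R1), so reducing the configuration does not change $C$. If $g(Z)\ge2$, Theorem 3(c) gives $N<336d$. Otherwise, Proposition 7 gives $N\le\max\{60,16d^2,6M(d)\}$. Both contradict the choice of $N$. ∎

## References

- [AM] A. O. L. Atkin and F. Morain, *Finding suitable curves for the elliptic curve method of factorization*, Math. Comp. 60 (1993), 399–405.
- [Fa] G. Faltings, *Endlichkeitssätze für abelsche Varietäten über Zahlkörpern*, Invent. Math. 73 (1983), 349–366.
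- [Fr] G. Frey, *Curves with infinitely many points of fixed degree*, Israel J. Math. 85 (1994), 79–83.
- [Ha] Y. O. Hamidoune, *On the connectivity of Cayley digraphs*, European J. Combin. 5 (1984), 309–312.
- [LS] M. J. Larsen and Y. Shi, *Genus zero tensor products*, arXiv preprint, July 2025.
- [Ma] B. Mazur, *Modular curves and the Eisenstein ideal*, Publ. Math. IHÉS 47 (1977), 33–186.
- [Me] L. Merel, *Bornes pour la torsion des courbes elliptiques sur les corps de nombres*, Invent. Math. 124 (1996), 437–449.
- [Ne] D. Neftin, *Injectivity of rational maps on rational points*, talk abstract, Journées Arithmétiques, Caen, 2017.
- [NZ] D. Neftin and M. E. Zieve, *Monodromy groups of indecomposable coverings of bounded genus*, arXiv:2403.17167.
- [O1] J. E. Olson, *On the sum of two sets in a group*, J. Number Theory 18 (1984), 110–120.
- [O2] L. D. Olson, *Points of finite order on elliptic curves with complex multiplication*, Manuscripta Math. 14 (1974), 195–205.
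- [Pa] F. Pakovich, *Lower bounds for genera of fiber products*, arXiv:2201.08231.
- [St] H. Stichtenoth, *Algebraic Function Fields and Codes*, 2nd ed., Springer, 2009.
- [Wa] F. H. Wang, *Monodromy groups of indecomposable rational functions*, slides, MIT PRIMES conference, 2017.
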